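# Join-the-shortest-queue with general service times: the many-server steady state

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the steady state of join-the-shortest-queue (JSQ) with non-exponential service times in the Halfin–Whitt regime and in every heavier many-server regime. The service laws covered include all phase-type and lognormal laws. With $n$ servers and load $\rho$, the probability of waiting vanishes exactly when $n(1-\rho)\to\infty$. When $1\ll n(1-\rho)\ll\sqrt n$, it is asymptotic to $2/(n(1-\rho))$, independently of the service law. Assuming only a finite mean, we also prove the Foss–Stolyar conjecture on join-the-idle-queue, with an exponential bound.

## 1. Introduction

Jobs arrive at $n$ identical servers as a Poisson process of rate $\lambda=\rho n<n$. Service times are independent copies of $S>0$, with law $G$, tail $\bar G$ and mean $1$. Put
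$$\Delta=n(1-\rho),\qquad m=\tfrac12ES^2,\qquad H(a)=\int_a^\infty\bar G .$$

Under JSQ, each server has an unbounded first-come-first-served queue. An arrival joins a shortest queue, with ties broken uniformly. Under join-the-idle-queue (JIQ), it joins an idle server if there is one, and a uniformly random server otherwise. Both systems are positive recurrent [4, 9].

A non-preemptive system is *idle-first* if an arrival that finds an idle server starts service at once, and no decision depends on future arrivals or on the size of a job that has not started. JSQ, JIQ and the central queue $M/G/n$ are idle-first.

Let $Q$ be the number of waiting jobs, $I$ the number of idle servers, and $P_w=P(I=0)$ the stationary probability of waiting. The mean wait is $EQ/\lambda$. We write
$$f*x(t)=\int_0^\infty f(a)x(t-a)\,da,\qquad f*d\mu(t)=\int_{(-\infty,t]}f(t-s)\,\mu(ds).$$

### Previous results

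For exponential service, JSQ is well understood.

- In the Halfin–Whitt regime $\Delta\sim\beta\sqrt n$, Eschenfeldt and Gamarnik [8] found the diffusion limit. Braverman [5] proved convergence of the stationary laws.
- Zhao, Banerjee and Mukherjee [18] found a Gamma limit for power-law $1\ll\Delta\ll\sqrt n$.
- Gupta and Walton [12] found the diffusion limit for fixed $\Delta$ (nondegenerate slowdown). An exponential limit for power-law $\Delta\to0$ is in [14].
- You [17] recently proved stationary limits for a class of policies, from fixed $\Delta$ to the Halfin–Whitt regime.
- Bhambay, Büke and Mukhopadhyay [2] extended the Halfin–Whitt theory to servers of different speeds; see also [6]. They list other scalings, convergence of means and non-exponential service as open directions.

Much less is known for non-exponential service. Foss and Stolyar [9] proved $P_w\to0$ under JIQ for fixed $\rho<1/2$, and conjectured the same for all $\rho<1$. This was known for decreasing hazard rates (see [9]). Liu, Gong and Ying [15] proved $P_w\to0$ for Coxian laws with finite buffers and $\rho=1-n^{-\alpha}$, $0<\alpha<1/2$.

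I know of no steady-state limit theorem, or even tightness result, for JSQ with non-exponential service when $1\lesssim\Delta\lesssim\sqrt n$. For the central queue, the Halfin–Whitt theory is developed in [16, 10, 1].

### New results

**Theorem 1.** For every $G$ with mean $1$, every idle-first system started empty, and every $T$, the expected number of jobs that arrive by time $T$ and must wait is at most
$$\lambda T\cdot\frac{12}{(1-\rho)^2}\,e^{-n(1-\rho)^2/18}.$$
Hence $P_w\le12(1-\rho)^{-2}e^{-n(1-\rho)^2/18}$ under JSQ and JIQ, and the Foss–Stolyar conjecture holds.

The remaining results concern stationary JSQ as $n\to\infty$, under the following assumption.

**(H)** All moments of $S$ are finite. $G$ has a density $g$ that is positive on $(0,\infty)$. The hazard rate $h=g/\bar G$ is bounded and Lipschitz.

Phase-type laws, lognormal laws, and gamma laws of shape at least $2$ satisfy (H).

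Let $B$ be a two-sided Brownian motion. Let $Z'$ be an independent continuous centred stationary Gaussian process with covariance $\int_0^\infty G(a)\bar G(a+|t|)\,da$. Then $Z=\bar G*dB+Z'$ has covariance $H(|t|)$. Consider the reflected Volterra system
$$q=H*d\mu,\qquad i=\beta-Z+q-g*q\ \ge0,\qquad \int i\,d\mu=0. \tag{V}$$
A *stationary solution* is a non-atomic random measure $\mu$ of finite intensity that satisfies (V) and two further conditions:

- $(dB,Z',\mu)$ is stationary;
- $B|_{[0,\infty)}$ is independent of $(B|_{(-\infty,0]},Z',\mu|_{(-\infty,0]})$.

**Theorem 2 (Halfin–Whitt regime).** Assume (H) and $\Delta/\sqrt n\to\beta\in(0,\infty)$. Then (V) has a stationary solution, and the law of $(q,i,\mu)$ is unique. The stationary processes $(Q,I)/\sqrt n$ converge weakly to $(q,i)$, locally uniformly in time. Moreover,
$$EQ/\sqrt n\to Eq(0)\in(0,\infty),\qquad \sqrt n\,P_w\to Eq(0)/m .$$

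For $0\le q<1$, let $\vartheta(q)\ge0$ solve $\int_0^\infty\bar G(a)e^{-\vartheta a}da=1-q$, and put $\eta(q)=1-Ee^{-\vartheta(q)S}$. Put $\eta(q)=1$ for $q\ge1$.

**Theorem 3 (all heavier regimes).** Assume (H), $\Delta=o(\sqrt n)$ and $\Delta\to\delta\in[0,\infty]$. The following limits hold in distribution, with convergence of means.

(a) If $\delta=\infty$, then $(1-\rho)Q$ converges to the Gamma law with density $m^{-2}xe^{-x/m}$, and
$$P_w\sim\frac{2}{n(1-\rho)},\qquad \text{mean wait}\sim\frac{ES^2}{n(1-\rho)}.$$

(b) If $0<\delta<\infty$, then $Q/n$ converges to a variable $q$ with density proportional to
$$\exp\Big\{-\frac1m\Big(\delta q+\int_q^\infty\Big(\frac1{\eta(u)}-1\Big)du\Big)\Big\},\qquad q>0,$$
and $P_w\to E\eta(q)$.

(c) If $\delta=0$, then $(1-\rho)Q$ converges to the exponential law of mean $m$, and $P_w\to1$.

**Corollary 4.** Under (H), JSQ has $P_w\to0$ if and only if $n(1-\rho)\to\infty$. The ratio of its mean wait to that of $M/G/n$ tends to $2$ in case (a) and to $1$ in case (c).

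We treat identical servers only, and do not determine optimal policies in general.

The main new tool is a maximum principle. The process $Q$ satisfies a renewal identity, like the one Reed [16] used for the central queue, and it increases only when $I=0$. These two facts replace the monotonicity that is lost with non-exponential service. They give Theorem 1 and a concentration estimate (Proposition 7), on which everything else rests.

## 2. The maximum principle: proof of Theorem 1

Let $A,K,D$ count arrivals, service starts and completions. An *overflow epoch* is the time of an arrival that finds no idle server. Let $U$ count these epochs, and let $V$ count service starts of jobs that waited. Then
$$dQ=dA-dK=dU-dV,\qquad dI=dD-dA+dU-dV. \tag{1}$$
Put $\alpha=\bar G*dA$ and $\Lambda=\bar G*dK$. Integrating $Q(t)-Q(t-a)$ against $G(da)$ gives
$$Q(t)-\int Q(t-a)\,G(da)=\alpha(t)-\Lambda(t). \tag{2}$$

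Start the system empty, with all processes zero at negative times. Put $\varepsilon=1-\rho$, $c=\varepsilon/4$ and $L=Q+cU$. The process $L$ increases only at overflow epochs. At such an epoch $\tau$, (2) and $dU\le dA$ give
$$L(\tau)-\sup_{s<\tau}L(s)\le L(\tau)-\int L(\tau-a)\,G(da)\le(1+c)\alpha(\tau)-\Lambda(\tau).$$
Sum the increments of the running maximum of $L$. Poisson arrivals see time averages, and an arrival adds $1$ to $\alpha$. Therefore
$$c\,EU(0,T]\le\lambda\int_0^TE\Big[\big((1+c)(\alpha(t)+1)-\Lambda(t)\big)^+;\,I(t)=0\Big]dt. \tag{3}$$

We may draw each service time when that service starts. A job starting at $t_j\le t$ is then in service at $t$ with conditional probability $\bar G(t-t_j)$. Successive conditioning and the Poisson exponential formula give, for $s,u>0$,
$$E\big[(1+s)^{n-I(t)}e^{-s\Lambda(t)}\big]\le1,\qquad Ee^{u\alpha(t)}\le e^{\lambda(e^u-1)}.$$
Take $s=\varepsilon/3$ and $u=(1+c)s\le\varepsilon/2$. Since $e^u-1\le u/(1-u/2)$,
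$$\rho(e^u-1)\le s\,\frac{(1-\varepsilon)(1+\varepsilon/4)}{1-\varepsilon/4}\le s(1-\varepsilon/2).$$
Cauchy–Schwarz and $\log(1+s)\ge s-s^2/2$ now yield
$$E\big[e^{\frac s2((1+c)\alpha(t)-\Lambda(t))};\,I(t)=0\big]\le e^{n(s^2-s\varepsilon)/4}=e^{-n\varepsilon^2/18}.$$
Insert $y^+\le(2/s)e^{sy/2-1}$ into (3). The resulting prefactor is at most $2e^{-3/4}/(cs)<12/\varepsilon^2$. This proves the bound. Letting $T\to\infty$ gives its stationary form.

In [9] the conjecture is stated as follows: for fixed $\rho<1$, the stationary fraction of servers with workload above $w$ converges to $\rho H(w)$. To deduce this, compare with the $M/G/\infty$ queue fed by the same jobs, which has that limit. A job that did not wait and has nobody behind it contributes equally to both profiles.

In either system, the mean number of jobs in service that waited under JIQ is $\lambda P_w$. Any other job with somebody behind it has either been joined during the last $T$ time units or been in service longer than $T$. The mean number of these is at most $\lambda(TP_w+H(T))$. Divide by $n$, let $n\to\infty$, and then let $T\to\infty$. ∎

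## 3. Concentration for idle-first systems

From now on (H) holds and systems are stationary on $\mathbb R$, so $EI=\Delta$. A process written without a time argument is evaluated at $0$. Constants depend on $G$ and on fixed auxiliary parameters, but not on $n$ or $\rho$.

The symbol $O_*(b)$ denotes a random variable whose $L^p$ norm is at most $C_pb$ for every $p<\infty$. Put
$$\sigma=\sqrt n+\Delta .$$
Martingales are estimated by the Burkholder–Rosenthal inequality [7]: for $p\ge2$,
$$E\sup|M|^p\le C_p\Big(E\langle M\rangle^{p/2}+E\sum|\text{jumps}|^p\Big).$$

In this section the system is any idle-first system whose decisions use only the observed history. If $a_i$ is the age of the service at server $i$, completions have intensity $\gamma=\sum_{i\text{ busy}}h(a_i)\le Cn$. In particular $K(0,1]=O_*(n)$.

**Lemma 5.** Let $f$ be a probability density on $(0,\infty)$ with all moments finite and with tail $\bar f$. There is a signed measure $\kappa$ on $[0,\infty)$, with all absolute moments finite, such that $\kappa*\bar f(a)=e^{-a}$ for $a\geq 0$. If $x$ is locally bounded, grows at most polynomially at $-\infty$, and $z=\kappa*(x-f*x)$, then
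$$x(t)-x(s)=z(t)-z(s)+\int_s^tz .$$
In particular, $x=f*x$ forces $x$ to be constant.

*Proof.* The measure $\delta_0-f+\bar f$ has Laplace transform $(1-\hat f(w))(1+w)/w$. This has no zero on $\{\operatorname{Re}w\ge0\}\cup\{\infty\}$. By the Wiener–Gelfand theorem [11, Chapters 2 and 4], that condition implies invertibility in each algebra $\mathbb C\delta_0+L^1((1+a)^kda)$.

Let $\kappa$ be the inverse, and put $\mathrm e(a)=e^{-a}$. Comparing transforms gives $\kappa*\bar f=\mathrm e$ and $\kappa*(\delta_0-f)=\delta_0-\mathrm e$. Thus $x=z+\mathrm e*x$ and $(\mathrm e*x)'=z$. ∎

Define
$$\omega_p=\Big\|\sup_{s,t\in[0,1]}|Q(t)-Q(s)|\Big\|_p<\infty,\qquad \Omega=\sup_{a\ge0}\frac{|Q(-a)-Q(0)|}{(1+a)^2}.$$
Summing over unit intervals gives $\|\Omega\|_p\le2\omega_p$.

For $\psi\in\{1,h\}$ put $Y_\psi(x)=\sum_{i\text{ busy}}\psi(a_i)1\{a_i\ge x\}$. Let $R$ be the total residual work of the jobs in service.

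**Lemma 6.** Uniformly in $x\ge0$,
$$(1+x)^2\Big|Y_\psi(x)-\lambda\int_x^\infty\psi\bar G\Big|+|R-\lambda m|\le O_*(\sqrt n)+C\Omega .$$

*Proof.* Let $f=\psi\bar G1_{[x,\infty)}$. Then $Y_\psi(x)-f*dK$ is a sum of bounded martingale differences, one for each service start. A start at time $-a$ contributes conditional variance at most $C\bar G(a)1\{a\ge x\}$. Also, $f*dA-\lambda\int f$ is a compensated Poisson integral. Since $K(0,1]=O_*(n)$ and $\bar G$ decays faster than any power,
$$|Y_\psi(x)-f*dK|+\Big|f*dA-\lambda\int f\Big|=O_*\big(\sqrt n\,(1+x)^{-2}\big). \tag{4}$$
Integration by parts bounds $|f*dA-f*dK|=|f*dQ|$ by $\Omega\int(1+a)^2|df(a)|\le C\Omega(1+x)^{-2}$.

For $R$, use the same argument with summands $(S-a)^+$ and $f=H$, noting that $\int H=m$. ∎

**Proposition 7.** For every $p\ge2$, $\omega_p\le C_p\sigma$. Consequently $\Omega$, $I$, $\gamma-\lambda$ and $R-\lambda m$ are all $O_*(\sigma)$.

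*Proof.* **Step 1: the noise.** Write (2) as
$$Q-g*Q=I+\zeta,\qquad \zeta=(\alpha-\lambda)+(n-I-\Lambda)-\Delta . \tag{5}$$
Direct differentiation gives
$$d\zeta=(dA-\lambda\,dt)-(dD-\gamma\,dt)+\big[(\lambda-g*dA)+(g*dK-\gamma)\big]dt. \tag{6}$$
By (4), $\zeta(0)=O_*(\sigma)$ and the square bracket is $O_*(\sqrt n)$. Hence $\zeta_T^*:=\sup_{[0,T]}|\zeta|$ satisfies $\|\zeta_T^*\|_p\le C_{p,T}\,\sigma$.

**Step 2: idleness controls oscillation.** Lemma 5 and (5) give $\omega_p\le C\|\sup_{[0,1]}I\|_p+C\sigma$.

Applying (1) from the last overflow epoch in $(s,t]$, if there is one, gives $I(t)\le I(s)+\sup_{s\le u\le t}(D-A)(u,t]$. Average over $s\in[t-\varepsilon,t]$, with $\varepsilon\le1$:
$$\sup_{[0,1]}I\le\frac1\varepsilon\int_{-1}^1I+\sqrt\varepsilon\,\Big(\int_{-1}^1|\gamma-\lambda|^2\Big)^{1/2}+O_*(\sqrt n).$$
Lemma 6 gives $\|\gamma-\lambda\|_p\le C(\sqrt n+\omega_p)$. Taking $\varepsilon$ small and writing $J=\int_0^1I$, we obtain
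$$\omega_p\le C\|J\|_p+C\sigma. \tag{7}$$

**Step 3: the maximum principle.** Fix an integer $T\ge1$; the constants $C$ below do not depend on $T$. Define $L$ by $(1+L)^2=T^{1/(2p)}$, and let $\varepsilon_L=E[(1+S)^2;S>L]$. All moments of $S$ are finite, so $T\varepsilon_L\le C$.

Put $\tilde Q=Q-Q(0)$. At an overflow epoch $t\in(0,T]$ we have $I(t)=0$, so (5) gives
$$\tilde Q(t)\le\zeta_T^*+\Omega\big((1+L)^2\bar G(t)+\varepsilon_L\big)+\int_0^tg(a)\tilde Q(t-a)\,da .$$
Let $\Gamma$ be the renewal function, so that $\Gamma(t)=1+\int_0^tg(a)\Gamma(t-a)da\le C(1+t)$. The nondecreasing function
$$\Phi(t)=(1+L)^2\Omega+(\zeta_T^*+\varepsilon_L\Omega)\Gamma(t)$$
satisfies the preceding inequality with equality. Between overflow epochs $\tilde Q$ does not increase. Induction over these epochs therefore gives $\tilde Q\le\Phi$ on $[0,T]$.

Since $(\bar G*Q)'=Q-g*Q$, integrating (5) yields
$$\int_0^TI\le\Phi(T)+C\Omega+T\zeta_T^*\le CT^{1/(2p)}\Omega+CT\zeta_T^* .$$

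**Step 4: closing the estimate.** Because $I\ge0$ is stationary and $y\mapsto y^p$ is superadditive, $\|\int_0^TI\|_p\ge T^{1/p}\|J\|_p$. Hence
$$\|J\|_p\le CT^{-1/(2p)}\omega_p+C_{p,T}\,\sigma .$$
Insert this into (7) and take $T$ large. The remaining claims follow from Lemma 6. ∎

## 4. The waiting jobs under JSQ

Now consider JSQ, with $n$ large and $\Delta\le n^{2/3}$. Let $X_i$ be the number of jobs at server $i$, and let $N_\ell=\#\{i:X_i\ge\ell\}$. Let $\gamma_\ell$ be the total completion rate of the servers with at most $\ell$ jobs.

The intensity of $V$ is $r=\gamma-\gamma_1\le CQ$. Since $U$ and $V$ have equal rates,
$$\lambda P_w=Er\le C\,EQ. \tag{8}$$

**Lemma 8.** The variables $\xi_i=(X_i-2-Q/n)^+$ are $O_*(\sigma/n)$. Hence $\Xi=\sum_i\xi_i=O_*(\sigma)$.

*Proof.* Let $\bar X=n^{-1}\sum_iX_i\le1+Q/n$. Outside the event $\mathcal E=\{X_i>1+\bar X\}$ we have $\xi_i=0$.

On $\mathcal E$, let $-\tau$ be the last arrival time at server $i$, and let $N$ be its number of completions since then. The server has been busy throughout, and JSQ gives
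$$X_i(0)+N=X_i(-\tau)\le1+\bar X(-\tau).$$
So $N\le\bar X(-\tau)-\bar X(0)$. If $\lfloor\tau\rfloor=j\ge1$, then
$$N\le n^{-1}\big(D(-j-1,0]-A(-j,0]\big)\le(1-\rho)j+O_*(\sqrt j),$$
because each server's completions are bounded by one plus a renewal count.

On the other hand, by symmetry the residual service time of server $i$ at time $-j$ has tail at most $H$. If it is busy throughout $[-j,0]$, it therefore completes at least $j-O_*(\sqrt j)$ jobs. As $\rho\ge1/2$, we get $P(\mathcal E,\lfloor\tau\rfloor=j)\le C_pj^{-p/2}$ for every $p$. Thus $\tau1_{\mathcal E}=O_*(1)$.

Finally, on $\mathcal E$ we have $X_i(0)\le2+Q(-\tau)/n$, so $\xi_i\le\Omega(1+\tau)^2/n$. ∎

Summing $X_i\le2+Q/n+\xi_i$ over the relevant servers gives $Q\le N_2(1+Q/n)+\Xi$ and $Q\le n+N_3Q/n+\Xi$. Consequently
$$N_2\ge\tfrac12(Q\wedge n)-\Xi,\qquad (n-N_2)Q\le n\big((Q\wedge n)+\Xi\big),\qquad (n-N_3)Q\le n(n+\Xi). \tag{9}$$

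Given $\varepsilon>0$, Lemma 6 shows that all but $\varepsilon n/2+O_*(\sigma)$ ages lie in a fixed compact subset of $(0,\infty)$. There $h$ is bounded below. So for some $c_\varepsilon>0$,
$$\text{every set of at least }\varepsilon n\text{ busy servers has completion rate at least }c_\varepsilon n-O_*(\sigma), \tag{10}$$
with the same error variable for all such sets.

Fix $\varepsilon\in(0,1/2)$ and define
$$\theta(t)=\frac{\lambda1\{I(t)=0\}}{\max(n-N_2(t),\varepsilon n)},\qquad \Theta(s,t]=\int_s^t\theta,\qquad F(a)=1-e^{-\Theta(-a,0]}.$$

**Lemma 9.** On the event $\{Q\le(1-2\varepsilon)n\}$,
$$Q=\lambda\int_0^\infty\bar GF+e_1,\qquad r=\lambda\int_0^\infty gF+e_2 .$$
Setting $e_1=e_2=0$ off this event, we have $e_k=O_*(\sigma)$ and $E|e_k|\le C(\sigma P_w^{1/4}+1)$.

*Proof.* Put $T=n^{1/10}$. Let $\tau$ be the first time from $-T$ on at which $Q>(1-\varepsilon)n$ or $\max_iX_i\ge3$.

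Outside an event whose probability is smaller than every power of $n$, three things hold:

- $\Omega(1+T)^2<\varepsilon n$;
- $\xi_i(-T)<\varepsilon$ for all $i$;
- all ages at time $0$ are below $T$.

Together with $Q(0)\le(1-2\varepsilon)n$, these imply $\tau>0$. Indeed, they give $Q\le(1-\varepsilon)n$ on $[-T,0]$ and $X_i(-T)<3$, and JSQ creates no third job while $Q<n$. The errors $e_k$ are always at most $Cn$, so the exceptional event is harmless.

Reveal each service time at its start. Consider the jobs $j$ that start at times $t_j\in(-T,0]$ and are still in service at time $0$. Let $\chi_j(s)$ indicate that nobody waits behind job $j$ at time $s$. Before $\tau$, each such job starts alone and is joined at rate $\theta(s)\chi_j(s)$. Hence
$$e(s)=\sum_{j:\,t_j\le s}\psi(-t_j)\big(e^{-\Theta(t_j,s]}-\chi_j(s)\big)$$
satisfies $de=-\theta e\,ds+dM$ up to $\tau\wedge0$. Here $M$ is a martingale stopped at that time, with bounded jumps and
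$$\langle M\rangle\le C\int_0^\infty\theta(-x)Y_1(x)\,dx .$$
When $\tau>0$ we have $e(0)=\int e^{-\Theta(s,0]}dM(s)$, a pathwise integral with a monotone weight. Thus $|e(0)|\le2\sup|M|$. On the good event,
$$\sum_{i:X_i=2}\psi(a_i)=\sum_{i\text{ busy}}\psi(a_i)F(a_i)+e(0)=\int_0^\infty Y_\psi(x)F'(x)\,dx+e(0).$$
The left side is $Q$ for $\psi=1$ and $r$ for $\psi=h$.

Now replace $Y_\psi(x)$ by $\lambda\int_x^\infty\psi\bar G$, using Lemma 6 and $0\le F'(x)\le\theta(-x)$. We have $\theta\le1/\varepsilon$, $\|\theta\|_2\le CP_w^{1/2}$ and $Y_1(x)=O_*(n(1+x)^{-2})$. So the replacement error is $O_*(\sigma)$, with absolute mean at most $C\sigma P_w^{1/2}$. Likewise $\sup|M|=O_*(\sqrt n)$, with mean at most $C\sqrt n\,P_w^{1/4}$. ∎

**Lemma 10.** $Q\wedge n\le Cr+O_*(\sigma)$.

*Proof.* If $Q>n/2$, then (9) gives $N_2\ge n/8$ or $\Xi\ge n/8$. In the first case use (10); the second case is immediate.

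If $Q\le n/2$, use Lemma 9 with $\varepsilon=1/4$. The process $U$ has intensity $\lambda1\{I=0\}$, and $dU=dQ+dV$, where $V$ has intensity at most $CQ$. Proposition 7 therefore gives
$$\lambda F(a)\le4\lambda\int_{-a}^01\{I=0\}\le CaQ(0)+O_*(\sigma(1+a)^3).$$
Since $F$ is nondecreasing, for each fixed $L$,
$$Q\le\lambda F(L)+CQ\int_L^\infty a\bar G(a)\,da+O_*(\sigma),\qquad r\ge\lambda\bar G(L)F(L)-O_*(\sigma).$$
Choose $L$ so that the coefficient of $Q$ on the right is at most $1/2$. ∎

## 5. The stationary bound

For $\ell=1,2$ put $I_\ell=\sum_i(\ell-X_i)^+$ and $Q_\ell=\sum_i(X_i-\ell)^+$, so that $I_1=I$ and $Q_1=Q$. Under JSQ, an arrival lowers $I_\ell$ whenever $I_\ell>0$. A completion raises $I_\ell$ at rate $\gamma_\ell$, and otherwise lowers $Q_\ell$.

Let $f\ge0$ with $f(0)=0$, put $\tilde f(k)=\sum_{j\le k}f(j)$, and let $\varphi$ be bounded. The stationary drift of $\tilde f(I_\ell)\varphi(Q_\ell)$ is zero, which gives
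$$E\big[(\gamma_\ell f(I_\ell+1)-\lambda f(I_\ell))\varphi(Q_\ell)\big]=E\big[(\gamma-\gamma_\ell)\tilde f(I_\ell)(\varphi(Q_\ell)-\varphi(Q_\ell-1))\big]. \tag{11}$$
The right side is nonnegative when $\varphi$ is nondecreasing.

We also use work decomposition, in the spirit of [3]. Let $W$ be the total workload, and let $P^I$ be the probability with density $I/\Delta$. The stationary drift of $e^{\mathrm iuW}$ is zero, so
$$E[Ie^{\mathrm iuW}]=\Big(n-\lambda\int_0^\infty e^{\mathrm iua}\bar G(a)\,da\Big)Ee^{\mathrm iuW}.$$
By the Pollaczek–Khinchine formula, this says
$$\operatorname{Law}_P(W)=\operatorname{Law}_{P^I}(W)*\operatorname{Law}(W_\rho), \tag{12}$$
where $W_\rho$ is the stationary $M/G/1$ workload at load $\rho$. Recall that $(1-\rho)W_\rho$ has mean $\rho m$. As $\rho\to1$ it converges to the exponential law of mean $m$, and so it is uniformly integrable.

Given $(I,Q,R)$, the variable $W-R$ is a sum of $Q$ independent service times. Also $ER=\lambda m$. Taking means in (12), with the value $+\infty$ allowed, gives
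$$\Delta\,EQ=\lambda m+E[IQ]+E[I(R-\lambda m)]. \tag{13}$$

The next estimate bounds an idleness-weighted tail by an ordinary tail. You [17] uses estimates of this kind for exponential service.

**Proposition 11.** For all $y\ge0$,
$$E[IQ;\,Q\ge y]\le C\sigma^2P(Q\ge y)^{1/2}.$$
Consequently $EQ\le C\sigma^2/\Delta$. If $\Delta=O(\sqrt n)$, the variables $x=(1-\rho)Q$ are uniformly integrable under both $P$ and $P^I$.

*Proof.* Take $\ell=1$, $f(k)=k$ and $\varphi=1\{Q\ge y\}$ in (11). Since $\gamma_1=\gamma-r$,
$$E[Ir;\,Q\ge y]\le E\big[\gamma_1+I|\gamma-\lambda|;\,Q\ge y\big]\le C\sigma^2P(Q\ge y)^{1/2}.$$
Next take $\varphi=(Q\wedge M)1\{Q\ge y\}$ and let $M\to\infty$. By (9) and Lemma 10,
$$\lambda E[IQ;\,Q\ge y]\le E[\gamma_1Q(I+1);\,Q\ge y]\le Cn\,E[Ir+O_*(\sigma^2);\,Q\ge y].$$
This proves the first claim. The second follows from (13) and Proposition 7.

Now let $\Delta=O(\sqrt n)$. Then $Ex\le C$ and $E^Ix\le C$, and
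$$E^I[x;\,x\ge y]\le CP(x\ge y)^{1/2}\le Cy^{-1/2}.$$
So $x$ is uniformly integrable under $P^I$. Put $x'=(1-\rho)(W-\lambda m)$. Proposition 7 and the conditional law of $W-R$ give
$$E(x'-x)^2+E^I(x'-x)^2\le C(1-\rho)^2\Big(\sigma^2+\frac{\sigma^3}\Delta+EQ+E^IQ\Big)\le\frac{C\Delta}{\sqrt n}. \tag{14}$$
Hence $x'$ is uniformly integrable under $P^I$. By (12) it is uniformly integrable under $P$, and by (14) so is $x$. ∎

## 6. Proof of Theorem 3 and Corollary 4

Assume $\Delta=o(\sqrt n)$ and $\Delta\to\delta$. By Proposition 7,
$$EI^2\le(EI)^{1/2}(EI^3)^{1/2}=o(n). \tag{15}$$
Pass to a subsequence along which the laws of $x$ under $P$ and $P^I$ converge, to $\pi$ and $\nu$ respectively. By (12) and (14), $\pi$ is the convolution of $\nu$ with the exponential law of mean $m$. Thus $\pi$ has a density $p$ on $(0,\infty)$, and in the sense of distributions there,
$$mp'+p=\nu. \tag{16}$$
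It remains to identify $\pi$. Convergence of means then follows from Proposition 11.

We need one preliminary estimate. Equation (11) with $\ell=2$, $f(k)=k$ and $\varphi=1$ gives
$$E[I_2(\gamma-\gamma_2)]=E[I_2(\gamma-\lambda)]+E\gamma_2\le Cn\sigma .$$
On $\{Q\ge(1+\varepsilon)n\}$, (9) gives $N_3\ge\varepsilon n/(1+\varepsilon)-\Xi$. By (10), $\gamma-\gamma_2\ge cn-O_*(\sigma)$ on that event. Therefore
$$E[I_2;\,Q\ge(1+\varepsilon)n]\le C_\varepsilon\sigma=o(n). \tag{17}$$

### The case δ = 0

Here $Q/n=x/\Delta\to\infty$ in probability, because $\pi$ has no atom at $0$. So $EI_2=o(n)$ by (17).

Use (11) with $f(k)=k$ and with $\varphi$ increasing to the identity, and apply (9). For $\ell=2$ this gives
$$\lambda E[I_2Q_2]\le Cn\,E[(n+\Xi)(I_2+1)]=o(n^3).$$
Since $Q\le Q_2+n$, we get $E[I_2Q]=o(n^2)$. For $\ell=1$, using $\gamma_1\le CI_2$, $EI\to0$ and (15),
$$\lambda E[IQ]\le Cn\,E[I(n+\Xi)]+CE[I_2Q]=o(n^2).$$
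Thus $E^Ix=E[IQ]/n\to0$. So $\nu$ is the unit mass at $0$, and $\pi$ is exponential. Also $1-P_w\le EI\to0$. This proves (c).

### The case δ > 0

Put $b(x)=x/m$ if $\delta=\infty$, and $b(x)=\delta\,\eta(x/\delta)$ otherwise.

**Step 1: $\Delta r/n-b(x)\to0$ in probability.**

By (8) and Proposition 11, the stationary random measures $\Delta\Theta$ have bounded intensity. Also $\Delta r/n\le Cx$. Consider any joint subsequential limit of $(x,\Delta r/n,\Delta\Theta)$. By Proposition 7, $(1-\rho)(Q(t)-Q(0))\to0$ in probability for each $t$. So the same limit $x$ appears at all times.

*Suppose $\delta=\infty$.* Take $\varepsilon=1/4$, and let $\mu$ be the limit of $\Delta\Theta$. Since $\Theta\to0$, Lemma 9 linearises, and bounded intensity controls the tails of its integrals. Almost surely,
$$x=\int\bar G(a)\,\mu(t-a,t]\,da\quad\text{for a.e. }t,\qquad \lim\frac{\Delta r}n=\int g(a)\,\mu(-a,0]\,da .$$
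Let $z(t)=\mu(0,t]-xt/m$, with signed increments for $t<0$. Since $\int a\bar G(a)\,da=m$, we have $z=\bar G*z$ almost everywhere. By the ergodic theorem, $z$ grows at most linearly. Lemma 5, applied to $\bar G*z$, shows that $z$ is constant. Thus $\mu$ is $x/m$ times Lebesgue measure, and the limit of $\Delta r/n$ is $x/m$.

*Suppose $\delta<\infty$.* Put $q=x/\delta$; almost surely $q\ne1$. On $\{q>1\}$, (17) and $\gamma_1\le CI_2$ give $r/n\to1$.

On $\{q<1-2\varepsilon\}$, Lemma 9 shows that the Lipschitz limit of $\Theta$ satisfies
$$\int\bar G(a)e^{-\Theta(t-a,t]}\,da=1-q\quad\text{for all }t .$$
With $\vartheta=\vartheta(q)$, define $w(t)=e^{\Theta(0,t]-\vartheta t}$ and the probability density $f(a)=\bar G(a)e^{-\vartheta a}/(1-q)$. The last display says that $w=f*w$.

The function $\bar f*w$ is finite, because $w(t-a)\le w(t)e^{\vartheta a}$ and $\bar f(a)\le e^{-\vartheta a}H(a)/(1-q)$. Its derivative is $w-f*w=0$, so it is constant. Since $h$ is bounded, $f\le C\bar f$. Hence $w=f*w$ is bounded, and by Lemma 5 it is constant. So $\Theta(s,t]=\vartheta(t-s)$, and Lemma 9 gives $r/n\to\eta(q)$. Letting $\varepsilon\downarrow0$ completes the step.

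**Step 2: $E[I^2;\,x\ge\varepsilon]\le C_\varepsilon\Delta^2$.**

Use (11) with $\ell=1$, $f(k)=k^2$ and $\varphi=1\{x\ge\varepsilon\}$. Since $\Delta$ is bounded below,
$$E[(\lambda-\gamma_1)I^2;\,x\ge\varepsilon]\le E[\gamma_1(2I+1)]\le Cn\Delta .$$
On $\{x\ge\varepsilon\}$, Lemma 10 and Proposition 7 give a variable $\Xi'=O_*(\sqrt n)$ such that
$$\lambda-\gamma_1=r+\lambda-\gamma\ \ge\ \frac{cn}\Delta-\Xi'\ \ge\ \frac{cn}{2\Delta}-\frac{\Delta\,\Xi'^2}{2cn}.$$
As $E[I^2\Xi'^2]\le Cn^2$, the claim follows.

**Step 3: averaging.**

This is a stationary form of the averaging of idleness in [12, 18]. Use (11) with $\ell=1$, $f(k)=k$ and $\varphi=\chi(x)$, where $\chi\in C_c^1(0,\infty)$.

The increment of $\varphi$ is $O(\Delta/n)$, and $r=O(n/\Delta)$ wherever the increment is nonzero. So the right side of (11) is $O(EI^2)=o(n)$. Also $E[I|\gamma-\lambda|]=o(n)$ by (15). Dividing by $n$,
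$$E^I\Big[\chi(x)\frac{\Delta r}n\Big]=E\Big[\chi(x)\Big(1-\frac rn\Big)\Big]+o(1).$$
On the support of $\chi$, $\Delta r/n$ is bounded, and $I/\Delta$ is bounded in $L^2$ by Step 2. Step 1 therefore applies on both sides:
$$\int\chi\, b\,d\nu=\int\chi\,(1-b/\delta)\,d\pi .$$
Combined with (16), this gives
$$mp'(x)=\Big(\frac1{b(x)}-\frac1\delta-1\Big)p(x),\qquad x>0 .$$
This equation determines the probability density $p$. Solving it gives the laws in (a) and (b).

Finally, $\Delta r/n\le Cx$ is uniformly integrable. So (8) gives $\Delta P_w\to\int b\,d\pi$. This limit is $2$ in case (a) and $\delta E\eta(q)$ in case (b). ∎

### Proof of Corollary 4

Suppose $\Delta\to\infty$. When $\Delta\ge n^{2/3}$, Theorem 1 gives $P_w\to0$. When $\Delta\le n^{2/3}$, (8) and Proposition 11 give $P_w\le C(1/\Delta+\Delta/n)\to0$. The converse follows from Theorem 3(b) and (c), along a subsequence.

Proposition 7, (13) and (15) also hold for $M/G/n$, where $IQ=0$. So its mean wait is asymptotic to $m/\Delta$ when $\Delta=o(\sqrt n)$. Compare this with Theorem 3. ∎

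## 7. Proof of Theorem 2

### Every subsequential limit solves (V)

By Proposition 11 and (8), $EQ=O(\sqrt n)$ and $P_w=O(n^{-1/2})$.

*The noise.* Let $N^\infty(t)$ be the number of jobs in the $M/G/\infty$ queue fed by the same jobs. Only jobs that waited contribute to $(n-I-\Lambda)-(N^\infty-\alpha)$. Ordered by service start, their contributions are martingale differences. Those have total expected variance at most $2E[\bar G*dU+\bar G*dV]=4\lambda P_w=o(n)$.

The central limit theorem for Poisson integrals now gives joint finite-dimensional convergence
$$n^{-1/2}\big(A(0,t]-\lambda t,\ \ n-I(t)-\Lambda(t),\ \ \zeta(t)+\Delta\big)\Rightarrow(B(t),Z'(t),Z(t)).$$
By (6) and (4), $(\zeta+\Delta)/\sqrt n$ is tight with continuous limits.

*Tightness.* The process $D-A-V$ is a martingale plus $\int(\gamma-\lambda-r)$. The martingale has bounded jumps and quadratic variation of rate $O(n)$. We have $\|\gamma-\lambda\|_2=O(\sqrt n)$ and $r\le CQ$. The supremum of $Q/\sqrt n$ over a bounded interval is tight, by Propositions 7 and 11. So $(D-A-V)/\sqrt n$ and $V/\sqrt n$ are tight with continuous limits.

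By (1), $(I,U)$ is the Skorokhod reflection of $D-A-V$, and $dQ=dU-dV$. Hence $(Q,I,U)/\sqrt n$ is tight. Every limit $(q,i,\mu)$ is continuous and jointly stationary with the noise. It satisfies $i\ge0$ and $\int i\,d\mu=0$, and $\mu$ has finite intensity.

*The equations.* Equation (5) gives $i=\beta-Z+q-g*q$. The bound on $EQ$ controls the tail of the convolution.

The martingale $U-\lambda\int1\{I=0\}$ has variance $O(\sqrt n)$ on bounded intervals, and $N_2/n\to0$ there. So $\lambda F(a)/\sqrt n\Rightarrow\mu(-a,0]$, jointly and locally uniformly in $a$. Also $E\lambda F(a)\le Ca\sqrt n$. In Lemma 9 we have $E|e_1|=o(\sqrt n)$. Therefore
$$q(t)=\int\bar G(a)\,\mu(t-a,t]\,da=H*d\mu(t).$$

*Non-anticipation.* Split $N^\infty-\alpha$ according to whether jobs arrive before or after time $0$. The later jobs are independent of the earlier jobs and of the past of $U$. Their contribution to $N^\infty-\alpha$ is uncorrelated with their arrival process, so the two have independent Gaussian limits. Hence $B|_{[0,\infty)}$ is independent of $(B|_{(-\infty,0]},Z',\mu|_{(-\infty,0]})$.

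Thus every limit is a stationary solution.

### Uniqueness

We use a change-of-measure coupling, in the spirit of [13]. Put $k=H-g*H$, with convolution on $[0,\infty)$. Then $k(0)=1$, and both $k$ and $k'=g*\bar G-g-\bar G$ are bounded and decay faster than any power. System (V) reads $i=\beta-Z+k*d\mu$.

*First, $i(0)>0$ almost surely.* If $i(0)=0$, then as $s\downarrow0$,
$$Z(0)-Z(-s)=i(-s)+\mu(-s,0]+O(s)\ge-O(s).$$
Since $H(s)=1-s+O(s^2)$, the processes $u\mapsto s^{-1/2}(Z(0)-Z(-us))$ converge in finite-dimensional law to $\sqrt2B$. By Fatou's lemma, for any finite set of positive numbers $u_j$,
$$P(i(0)=0)\le P\big(\min_j\sqrt2B(u_j)\ge-1\big).$$
The right side can be made arbitrarily small.

*Second, the past and the noise determine the future.* For $t\ge0$ put
$$l(t)=\mu(0,t],\qquad f(t)=\beta-Z(t)+\int_{(-\infty,0]}k(t-s)\,\mu(ds).$$
Then $i(t)=f(t)+l(t)+\int_0^tk'(t-s)l(s)\,ds$, and so
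$$l(t)=\sup_{0\le u\le t}\Big(-f(u)-\int_0^uk'(u-s)l(s)\,ds\Big)^+ .$$
By Picard iteration and Gronwall's inequality, this equation has a unique solution, which depends measurably on $f$.

*Third, the coupling.* Take two stationary solutions. Realise them with the same $(B,Z')$, conditionally independently given that pair. Let $\mathcal H$ be generated by $Z'$ and the pasts of $B,\mu_1,\mu_2$ at time $0$.

By non-anticipation, the conditional law of the past of each $\mu_j$ given $(B,Z')$ does not depend on $B^+=B|_{[0,\infty)}$. So $B^+$ is independent of $\mathcal H$.

Fix a bounded measurable functional of $(i,\mu)$ on a bounded time interval. Let $\Psi_j$ be its long-run forward time average along solution $j$. By the second step, $\Psi_j$ is a measurable function of $\mathcal H$-data and $B^+$. By Birkhoff's theorem, it equals the backward time average $\Psi_j^-$ almost surely, and $\Psi_j^-$ is $\mathcal H$-measurable.

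Let $\varepsilon>0$ and put $w(t)=\min(t/\varepsilon,1)\,(f_1(t)-f_2(t))$ for $t\ge0$. This function is $\mathcal H$-measurable. Since $\mu_j(-a,0]=O(a)$ as $a\to\infty$, both $w$ and $w'$ lie in $L^2(0,\infty)$.

Take $\kappa$ from Lemma 5 for the density $g$, and set $v=\kappa*(w+w')$. Then $v\in L^2(0,\infty)$, and $\bar G*v=w$ because $w(0)=0$.

Drive solution 2 by $B^+-\int_0^\cdot v$ in place of $B^+$. Its forcing becomes $f_2+w$. By the Cameron–Martin theorem, given $\mathcal H$, this shift preserves null sets. So the forward average of the shifted solution is still $\Psi_2^-$.

The function $f_2+w$ equals $f_1$ after time $\varepsilon$. Before that time it is a convex combination of $f_1$ and $f_2$. If both are positive on $[0,\varepsilon]$, the shifted solution 2 therefore has regulator $l_1$ and agrees with solution 1 after time $\varepsilon$. On this event $\Psi_1^-=\Psi_2^-$.

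Since $f_j(0)=i_j(0)>0$, the probability of this event tends to $1$ as $\varepsilon\downarrow0$. Hence $E\Psi_1^-=E\Psi_2^-$, so the functional has the same mean under both solutions. The law of $(i,\mu)$, and with it that of $(q,i,\mu)$, is unique. Weak convergence of the whole sequence follows.

### Means

Proposition 11 gives $EQ/\sqrt n\to Eq(0)$.

We have $U(0,1]\le Q(1)+V(0,1]$. Moreover, $V(0,1]$ is at most $C\int_0^1Q$ plus a martingale term of variance $O(\sqrt n)$. So $U(0,1]/\sqrt n$ is uniformly integrable, and
$$\sqrt n\,P_w\to E\mu(0,1]=Eq(0)/m .$$
This limit is positive. Otherwise $\mu=0$, and $i=\beta-Z$ would be negative with positive probability. ∎
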